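\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\def\C{\mathbb C}\def\Z{\mathbb Z}\def\N{\mathbb N}\def\R{\mathbb R}
\def\tB{\widetilde B}\def\hB{\widehat B}\def\hy{\hat y}\def\vt{\vartheta}
\def\cP{\mathcal P}\def\cL{\mathcal L}\def\cY{\mathcal Y}\def\cW{\mathcal W}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cO{\mathcal O}\def\cK{\mathcal K}
\DeclareMathOperator{\In}{in}\DeclareMathOperator{\val}{val}

\begin{document}

\title[A geometric interpretation of theta functions]{A geometric interpretation of theta functions:\\ the Mirkovi\'c--Vilonen basis is the theta basis}
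\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every Laurent coefficient of a theta function of a skew-symmetrizable cluster algebra, and hence of a cluster variable, counts the small solutions of an explicit system of equations. We deduce that, for every complex simple group, the Mirkovi\'c--Vilonen basis of $\C[N]$ coincides with the theta basis of Gross, Hacking, Keel and Kontsevich. In particular it contains all cluster monomials.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the theta functions of a cluster algebra of geometric type. Fix an extended exchange matrix $\tB=(b_{ij})$, with rows indexed by $\{1,\dots,m\}$ and columns indexed by the subset $J$ of exchangeable indices. Its principal part is skew-symmetrizable. We assume that its columns are linearly independent, as is always the case for principal coefficients.

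For the cluster algebra of an unpunctured surface, Schiffler and Thomas \cite{ST,S} expanded the cluster variables as sums over paths. Br\"ustle and Zhang \cite{BZ} showed that the coefficients in this formula count submodules of a string module given by substrings, and concluded that the formula agrees with the cluster character. They also recall from \cite{DT} that the agreement stops at closed curves. There the paths produce Chebyshev polynomials of the first kind, and the modules produce those of the second kind.

Both families are now known to belong to general bases. The elements of the second kind lie in the common triangular basis \cite{QS}, which generalizes Lusztig's dual canonical basis. Those of the first kind are theta functions \cite{MQ}. Theta functions $\vt_p$, for $p\in\Z^m$, were defined by Gross, Hacking, Keel and Kontsevich \cite{GHKK} by means of broken lines in a recursively constructed scattering diagram, and they include all cluster monomials. Two questions remain: what do their coefficients count, and which basis of representation theory do they form?

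To answer the first, let $e\in\N^J$ and choose general polynomials $g_i\in\C[t]$ of degree less than $e_i$. We look for monic polynomials $Q_i$ of degree $e_i$, for $i\in J$, such that $\prod Q_i$ has simple nonzero roots and
\begin{equation}\label{bethe}
s\,g_i(z)\,z^{p_i}\prod_{j\neq i}Q_j(z)^{b_{ij}}=-1\qquad\text{for all $i\in J$ and all roots $z$ of $Q_i$}.
\end{equation}
Here $s\ne0$ is a small parameter. Let $\mu_e(p)$ be the number of solutions whose roots all tend to $0$ with $s$.

\begin{theorem}\label{A}
For every $p\in\Z^m$ we have
$$\vt_p=\sum_{e\in\N^J}\mu_e(p)\,x^{p+\tB e}.$$
\end{theorem}

For the second question, let $N$ be a maximal unipotent subgroup of a complex simple group $G$. The ring $\C[N]$ is a cluster algebra, and it carries three bases of geometric origin. The dual semicanonical basis consists of cluster characters and contains the cluster monomials \cite{GLS}. So does the dual canonical basis contain them \cite{KKKO}. (Both statements are for simply-laced $G$.) The third is the Mirkovi\'c--Vilonen basis, or MV basis, which comes from the fundamental classes of the cycles in the geometric Satake correspondence \cite{MV,BKK}.

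The expectation that the MV basis contains the cluster monomials goes back to Anderson and Kogan \cite{AK}. It was confirmed for certain initial seeds by Baumann, Gaussent and Littelmann \cite{BGL}. The examples of \cite{BKK} show that the three bases differ, and they suggest that the MV basis is the theta basis; see Kamnitzer's survey \cite{Ka2}. Our main result establishes this in all types.

\begin{theorem}\label{B}
For every complex simple group $G$, the MV basis of $\C[N]$ is the set of theta functions which lie in $\C[N]$. In particular, it contains every cluster monomial.
\end{theorem}

The two theorems are linked as follows. MV cycles are multiplied by letting two poles of a map from a disc to the dual group $N^\vee$ collide. The exchange relations of $N^\vee$ force the zeros of the flag minors along this disc to satisfy equations of the form \eqref{bethe}.

\medskip
The principle that theta functions count rational curves is not ours. It appears for logarithmic Gromov--Witten invariants in \cite{GPS,AG}. The closest result to Theorem~\ref{A} is that of Keel and Yu \cite{KY}, who use naive counts of non-archimedean curves and compare them with \cite{GHKK} for skew-symmetric cluster varieties under an affineness hypothesis. Our proof is independent of these works. It covers all skew-symmetrizable matrices, and it produces the counts as multiplicities of limit cycles, which is the form needed for Theorem~\ref{B}. The description of MV cycles by loops with prescribed valuations is due to Kamnitzer \cite{Ka1}, and Goncharov and Shen \cite{GS} related it to mirror symmetry. Reading equations from the zeros of minors is a familiar device in the Bethe ansatz.

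\medskip
Section 2 fixes notation for cluster algebras and describes the seed of $\C[N]$. Section 3 recalls the expansion of theta functions by broken lines. In Section 4 we prove Theorem~\ref{A} and a companion formula for products. In Section 5 we compare that formula with the product of MV cycles and prove Theorem~\ref{B}.

\section{Cluster algebras}

\subsection{Definitions}
Let $B=(b_{ij})_{i,j\in J}$ be the principal part of $\tB$, and choose positive integers $\delta_i$ with $\delta_ib_{ij}=-\delta_jb_{ji}$. We write $x^p=\prod x_i^{p_i}$, $\hy^e=x^{\tB e}$, $|e|=\sum e_i$ and $[b]_+=\max(b,0)$. The standard basis vectors are denoted by $\epsilon_i$.

Mutation at $k\in J$ replaces $x_k$ by the element $x_k'$ with
$$x_kx_k'=\prod_i x_i^{[b_{ik}]_+}+\prod_i x_i^{[-b_{ik}]_+}.$$
The cluster algebra $A$ is generated over $\C$ by the variables of all seeds reached by mutations \cite{FZ}. We do not invert the frozen variables. A \emph{cluster monomial} is a monomial in the variables of one seed. The Laurent phenomenon and \cite[Lemma 4.1]{BFZ} give
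\begin{equation}\label{upper}
A\subset\C[x_k,\,x_k',\,x_i^{\pm1}\ (i\ne k)]\qquad\text{for all }k\in J.
\end{equation}

For $e\in\N^J$ and $\xi\in\R^m$ put $(e,\xi)=\sum_{i\in J}\delta_ie_i\xi_i$, so that $(e,\tB e)=0$. If $d\in\N^J$ is primitive, let $\ell_d$ be the primitive integral linear form which is a positive multiple of $(d,-)$.

\subsection{The cluster algebra of a unipotent group}\label{unip}
We take $G$ simply connected, with Cartan matrix $a_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle$ and fundamental weights $\omega_i$. Fix a reduced word $(i_1,\dots,i_m)$ for the longest element of the Weyl group. Put $w_k=s_{i_1}\cdots s_{i_k}$ and $\beta_k=w_{k-1}\alpha_{i_k}$. Let $k^+$ and $k^-$ be the next and the previous position carrying the letter $i_k$, with the values $m+1$ and $0$ if there is none. Let $J=\{k\mid k^+\le m\}$. If $k\in J$ or $l\in J$, set
\begin{equation}\label{matrix}
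b_{kl}=\begin{cases}1&\text{if }l=k^+,\\ -1&\text{if }l=k^-,\\ a_{i_ki_l}&\text{if }k<l<k^+<l^+,\\ -a_{i_ki_l}&\text{if }l<k<l^+<k^+,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
Let $v_k$ be the standard extremal vector of weight $w_k\omega_{i_k}$ in the irreducible module $L(\omega_{i_k})$. For $u\in N$, the \emph{flag minor} $x_k(u)$ is the coefficient of the highest weight vector in $uv_k$.

\begin{thm}[\cite{BFZ,GLS,De,GY}]
The ring $\C[N]$ is the cluster algebra with initial variables $x_1,\dots,x_m$ and matrix $\tB=(b_{kl})_{l\in J}$.
\end{thm}

In particular the $x_k$ identify the open set where none of them vanishes with $(\C^*)^m$. Their zero divisors are distinct, reduced and irreducible, since they are open parts of translates of Schubert divisors.

All this applies to the unipotent subgroup $N^\vee$ of the Langlands dual group $G^\vee$, viewed inside the simply connected cover. We denote the corresponding vectors and minors by $v_k^\vee$ and $X_k$. Transposing the Cartan matrix replaces \eqref{matrix} by its negative transpose. Hence the exchange relations of $N^\vee$ are read from the \emph{rows} of \eqref{matrix}:
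\begin{equation}\label{dualex}
X_kX_k'=\prod_lX_l^{[b_{kl}]_+}+\prod_lX_l^{[-b_{kl}]_+}\qquad(k\in J).
\end{equation}

\section{The expansion by broken lines}

In this section and the next, $\tB$ is arbitrary. To work \emph{to order $r$} means to discard the terms $\hy^e$ with $|e|>r$. A point $\xi\in\R^m$ is \emph{$r$-generic} if $(e,\xi)\ne0$ whenever $0<|e|\le r$.

\subsection{Scattering diagrams}
A \emph{wall} consists of a closed rational cone $\mathfrak d\subset\ker\ell_d$ of codimension one in $\R^m$, for a primitive $d\in\N^J$, and a power series $f$ in $\hy^d$ with constant term $1$. It is \emph{outgoing} if $\tB d\notin\mathfrak d$. Crossing it in the direction of increasing $\ell_d$ acts by
$$x^p\longmapsto x^pf^{-\ell_d(p)}.$$
A scattering diagram is a collection of walls, finite to each order. It is \emph{consistent} if the crossings along every generic closed path compose to the identity. The \emph{initial walls} are $(\{\xi_i=0\},\,1+\hy^{\epsilon_i})$ for $i\in J$.

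\begin{thm}[{\cite[Theorem 1.12]{GHKK}}]\label{unique}
Up to equivalence, there is exactly one consistent diagram $\mathfrak D$ which consists of the initial walls and of outgoing walls.
\end{thm}

\begin{rem}
Uniqueness also holds to each finite order. Suppose that two such diagrams agree to order $|e|-1$. By consistency, the difference of their coefficients of $\hy^e$ is constant along the hyperplane $(e,-)=0$. It vanishes near $\tB e$, and hence everywhere.
\end{rem}

\subsection{Theta functions}
A \emph{broken line} for $p$ is a piecewise linear path which comes from infinity and ends at a generic point $\xi$. Each segment carries a monomial $cx^{p'}$ and has velocity $-p'$. The first monomial is $x^p$. The path bends only when it crosses a wall, where $cx^{p'}$ is replaced by a term of $cx^{p'}f^{|\ell_d(p')|}$. The sum of the final monomials of all these lines is denoted by $\vt_{p,\xi}$. If all $\xi_i$ are positive, it is denoted by $\vt_p$.

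\begin{thm}[{\cite[Theorems 3.5 and 4.9]{GHKK}}]\label{ghkk}
As $\xi$ moves, $\vt_{p,\xi}$ changes by the wall-crossings of $\mathfrak D$. Every cluster monomial is the theta function of its $g$-vector. In particular $\vt_p=x^p$ for $p\in\N^m$.
\end{thm}

We will recognize theta functions by the following standard criterion.

\begin{lem}\label{criterion}
Let $\theta_\xi=x^p(1+\cdots)$ be series in $\hy$, given to order $r$ for $r$-generic $\xi$, which change by the wall-crossings of $\mathfrak D$. Let $\eta$ be $r$-generic. Suppose that for $0<|e|\le r$ and $K\gg0$, the monomial $x^{p+\tB e}$ does not occur in $\theta_\xi$ for $\xi=K(p+\tB e)+\eta$. Then $\theta_\xi=\vt_{p,\xi}$ to order $r$.
\end{lem}

\begin{proof}
The series $\vt_{p,\xi}$ has the same vanishing property. Indeed, the last segment of a broken line with final exponent $p+\tB e$ lies on the ray $\xi+\R_{\ge0}(p+\tB e)$. For $\xi$ at or near the stated point this ray is $r$-generic, so the line has no bend. Now a term of lowest order in $\theta_\xi-\vt_{p,\xi}$ is unchanged by wall-crossing. It is therefore independent of $\xi$, and so it is zero.
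\end{proof}

\section{An enumerative interpretation of theta functions}

\subsection{Limit cycles}
For $e\in\N^J$ let $\cP_e$ be the variety of tuples $(Q,R)=(Q_i,R_i)_{i\in J}$, where $Q_i\in\C[t]$ is monic of degree $e_i$ and $R_i$ is a unit of $\C[t]/(Q_i)$. We represent $R_i$ by a polynomial of degree less than $e_i$, so that $\cP_e$ is open in $\C^{2|e|}$.

Operations on tuples are componentwise. For instance $t^p=(t^{p_i})_{i\in J}$, and we put $Q^B=(\prod_jQ_j^{b_{ij}})_{i\in J}$. The \emph{central fibre}
$$F_e=\{Q=t^e\}\subset\cP_e$$
is irreducible of dimension $|e|$.

\begin{defn}
Let $p,q\in\Z^m$ and $a\in\C^*$. We denote by $L_e(p,q;a)$ the closure in $\cP_e$ of the set of pairs $(Q,R)$ such that $\prod Q_i$ has simple roots different from $0$ and $a$, and
\begin{equation}\label{graph}
R\,t^p(t-a)^q\,Q^B\equiv-1\pmod Q.
\end{equation}
For $q=0$ it does not depend on $a$, and we write $L_e(p)$.
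\end{defn}

Equation \eqref{graph} determines $R$ from $Q$, so these varieties are irreducible of dimension $|e|$. The variety $L_e(0)$ is invariant under translations of $t$.

The torus $T=(\C^*)^J$ acts on $\cP_e$ by scaling the $R_i$. For a cycle $Y$ and $\xi\in\Z^m$, define the limit cycle
$$\In_\xi Y=\lim_{s\to0}s^{-\xi}\cdot Y .$$
Only the coordinates of $\xi$ in $J$ matter. We use two properties of Gr\"obner degenerations \cite[Chapters 1 and 2]{St}, applied to the projective closure. First, $\In_\xi Y$ is constant on the relatively open cones of a complete rational fan, which defines it for real $\xi$. Second,
\begin{equation}\label{trans}
\In_{K\xi+\eta}Y=\In_\eta\In_\xi Y\qquad\text{for }K\gg0.
\end{equation}
Let $\mu_e(p,\xi)$ be the multiplicity of $F_e$ in $\In_\xi L_e(p)$, and put
$$\theta_{p,\xi}=\sum_e\mu_e(p,\xi)\,x^{p+\tB e}.$$

\begin{rem}\label{normal}
Let $\cY$ be an irreducible variety, $s$ a nonzero function on it, and $P$ a general point of a component $F$ of $\{s=0\}$. At each point over $P$ the normalization of $\cY$ is smooth, and $s$ is a power of a local coordinate. The multiplicity of $F$ is the sum of these exponents \cite[Example 1.2.3]{Fu}.
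\end{rem}

\begin{lem}\label{count}
Let $Y\subset\cP_e$ be closed and irreducible of dimension $|e|$, let $\xi\in\Z^m$, and let $g$ be general with $\deg g_i<e_i$. The multiplicity of $F_e$ in $\In_\xi Y$ is the number of tuples $Q$ near $t^e$ with $(Q,s^\xi g)\in Y$, for small $s\ne0$. These points avoid any given proper closed subset of $Y$.
\end{lem}

\begin{proof}
Let $\cY\subset\cP_e\times\C$ be the closure of the family $s^{-\xi}Y$. The point $(t^e,g,0)$ lies on no component of $\{s=0\}$ other than $F_e$. If it belongs to $\cY$, the projection $(R,s):\cY\to\C^{|e|+1}$ is therefore finite near it. By Remark~\ref{normal} its local degree is the multiplicity. Finally, the line $\{g\}\times\C$ meets the image of the ramification locus, and that of the given subset, in finitely many points.
\end{proof}

In particular, the number $\mu_e(p)$ of the introduction is $\mu_e(p,\xi)$ for $\xi=(1,\dots,1)$. The next two lemmas control the limit cycles.

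\begin{lem}[Factorization]\label{factor}
Let $U_1,\dots,U_k\subset\C$ be disjoint open sets. Consider the open subset of $\cP_e$ where $Q=Q^1\cdots Q^k$, with $Q^\alpha$ of degree $e^\alpha$ and with roots in $U_\alpha$. It is $T$-equivariantly isomorphic to an open subset of $\prod\cP_{e^\alpha}$. Under this isomorphism $L_e(p,q;a)$ corresponds to $\prod L_{e^\alpha}(p^\alpha,q^\alpha;a)$. Here $p^\alpha=p$ if $0\in U_\alpha$, $q^\alpha=q$ if $a\in U_\alpha$, and they are zero otherwise. The limit cycles factor in the same way.
\end{lem}

\begin{proof}
Let $R^\alpha$ be the class of $R\,t^{p-p^\alpha}(t-a)^{q-q^\alpha}(Q/Q^\alpha)^B$ modulo $Q^\alpha$. By the Chinese remainder theorem, the map $(Q,R)\mapsto(Q^\alpha,R^\alpha)_\alpha$ is an analytic isomorphism onto an open set, and it splits \eqref{graph} as claimed. Specialization of cycles commutes with products \cite[Section 10.1]{Fu}.
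\end{proof}

\begin{lem}[Reciprocity]\label{recip}
Let $(Q,R)\in\cP_e$ be a limit of points of $s^{-\xi}L_e(p,q;a')$, with $s\to0$ and $a'\to a$. Let $\tau\neq0$ be a root of $Q$ with multiplicity vector $c\ne0$, and assume $\tau\ne a$ unless $q=0$. Then $(c,\xi)=0$, and the tuple $\Phi=R\,t^p(t-a)^q\bigl(Q/(t-\tau)^c\bigr)^B$ satisfies
$$\prod_i\Phi_i(\tau)^{\delta_ic_i}=\pm1.$$
\end{lem}

\begin{proof}
We may assume that the approximating points satisfy \eqref{graph} with $s^\xi R$ in place of $R$. For each root $z$ of $Q_i$ which tends to $\tau$, evaluate the $i$-th equation at $z$ and raise it to the power $\delta_i$. Multiply these identities. Two such roots $z,z'$ contribute $(z-z')^{\delta_ib_{ij}}(z'-z)^{\delta_jb_{ji}}=\pm1$. What remains is $s^{(c,\xi)}$ times a quantity which tends to $\prod\Phi_i(\tau)^{\delta_ic_i}\in\C^*$. As the product is $\pm1$, both assertions follow.
\end{proof}

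Thus, if $\xi$ is $r$-generic and $|e|\le r$, then $\In_\xi L_e(p)$ is a multiple of $F_e$. Since $F_e$ is $T$-invariant, \eqref{trans} shows that $\theta_{p,\xi}$ is, to order $r$, locally constant on the $r$-generic set.

\subsection{Wall-crossing}
Let $d$ be primitive with $|d|\le r$, and write $\ell=\ell_d=\sum\ell_i\xi_i$. Let $\xi\in\ker\ell$ be an integral point which lies on no other hyperplane $(e,-)=0$ with $0<|e|\le r$. For $k\ge1$ and a root of unity $\zeta$, let
$$H_{k,\zeta}=\Bigl\{(Q,R)\in\cP_{kd}\ \Big|\ Q=(t-\tau)^{kd}\text{ and }\prod_iR_i(\tau)^{\ell_i}=\zeta\text{ for some }\tau\in\C\Bigr\}.$$
It has dimension $|kd|$, and it is irreducible because $\ell$ is primitive. Let $h_{k,\zeta}$ be its multiplicity in $\In_\xi L_{kd}(0)$. To order $r$, define
$$f_\xi=\prod_\zeta\Bigl(1+\sum_{k\geq1}h_{k,\zeta}\,\hy^{kd}\Bigr).$$

\begin{prop}\label{wall}
Let $\eta\in\Z^m$ with $\pm\ell(\eta)>0$. For $K\gg0$ we have, to order $r$,
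$$\theta_{p,K\xi+\eta}=\sum_{e'}\mu_{e'}(p,\xi)\,x^{p+\tB e'}f_\xi^{\,[\mp\ell(p+\tB e')]_+}.$$
In particular $\theta_{p,-}$ changes at $\xi$ by the wall-crossing with function $f_\xi$.
\end{prop}

\begin{proof}
Let $|e|\le r$. By Lemma~\ref{recip}, a point of $\In_\xi L_e(p)$ has
$$Q=t^{e'}\prod_\alpha(t-\tau_\alpha)^{k_\alpha d}$$
with distinct nonzero $\tau_\alpha$. Put $p'=p+\tB e'$. Since $\ell(\tB d)=0$, the second assertion of that lemma becomes
\begin{equation}\label{root}
\tau_\alpha^{\ell(p')}\prod_iR_i(\tau_\alpha)^{\ell_i}=\zeta_\alpha,
\end{equation}
where $\zeta_\alpha$ is a root of unity of bounded order.

The \emph{type} $\sigma$ of the point consists of $e'$ and the multiset of pairs $(k_\alpha,\zeta_\alpha)$. The points of $\cP_e$ of type $\sigma$ form an irreducible set $Y_\sigma$ of dimension $|e|$. In the product decomposition of Lemma~\ref{factor}, this set is locally $F_{e'}\times\prod H_{k_\alpha,\zeta_\alpha}$. Since the limit cycle has pure dimension $|e|$, we obtain
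\begin{equation}\label{types}
\In_\xi L_e(p)=\sum_\sigma\mu_{e'}(p,\xi)\prod_\alpha h_{k_\alpha,\zeta_\alpha}\cdot[\,\overline Y_\sigma].
\end{equation}

By \eqref{trans} it remains to find the multiplicity of $F_e$ in $\In_\eta\overline Y_\sigma$. Following Lemma~\ref{count}, we substitute $R=s^\eta g$ in \eqref{root} and get
$$s^{\ell(\eta)}\,\tau^{\ell(p')}\prod_ig_i(\tau)^{\ell_i}=\zeta .$$
This equation has exactly $[\mp\ell(p')]_+$ nonzero solutions $\tau$ which tend to $0$ with $s$. Different values of $\zeta$ give different solutions. So for fixed $e'$, the tuples $Q$ to be counted arise by giving each solution $\tau$ a multiplicity $kd$ with $k\ge0$. In \eqref{types} this choice has weight $h_{k,\zeta}$ if $k\ge1$, and weight $1$ if $k=0$. The sum over all choices is $f_\xi^{[\mp\ell(p')]_+}$.

The last assertion follows from $[-\ell(p')]_+-[\ell(p')]_+=-\ell(p')$.
\end{proof}

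\begin{example}\label{initial}
Let $d=\epsilon_i$, so that $\xi_i=0$. Then $L_{kd}(0)=\{R_i=-1\}$ is its own limit. It equals $H_{1,-1}$ for $k=1$, and it is none of the $H_{k,\zeta}$ for $k\ge2$. Hence $f_\xi=1+\hy^{\epsilon_i}$.
\end{example}

\subsection{Rescaling}
We say that $Y\subset\cP_e$ is \emph{homogeneous of degree} $v\in\Z^m$ if it is stable under the maps
\begin{equation}\label{scale}
(Q(t),R(t))\longmapsto\bigl(\lambda^eQ(t/\lambda),\ \lambda^{-v}R(t/\lambda)\bigr),\qquad\lambda\in\C^*.
\end{equation}
By \eqref{graph}, the variety $L_e(p)$ is homogeneous of degree $p+\tB e$.

\begin{lem}\label{vanish}
Let $Y\ne F_e$ be closed, irreducible of dimension $|e|$, and homogeneous of degree $v$. Let $\eta\in\Z^m$. Then for $K\gg0$ the support of $\In_{Kv+\eta}Y$ is not equal to $F_e$.
\end{lem}

\begin{proof}
Some non-leading coefficient $y$ of some $Q_i$ is not identically zero on $Y$. The function $y$ and the $|e|$ coefficients of $R$ are algebraically dependent on $Y$. Dividing a relation by a power of $y$, we find a polynomial $\Psi$ with $\Psi(y,R)=0$ on $Y$ and $\Psi(0,R)\not\equiv0$. Choose $g$ with $(t^e,g)\in F_e$ and $\Psi(0,g)\ne0$. Then $\Psi(0,s^\eta g)$ is a nonzero Laurent polynomial in $s$.

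Suppose that the support is $F_e$ for $\xi=Kv+\eta$, with $K\geq 1$. Let $\cY$ be the closure of the family $s^{-\xi}Y$; it has dimension $|e|+1$. The $|e|$ equations $R(t)=g(s^Kt)$ cut out a subset of $\cY$ whose components have positive dimension. This subset has exactly one point with $s=0$, namely $(t^e,g(0),0)$. A curve through that point provides elements
$$\bigl(Q,\ s^{Kv+\eta}g(s^Kt)\bigr)\in Y\qquad\text{with }s\to0\text{ and }Q\to t^e.$$
Apply \eqref{scale} with $\lambda=s^K$. We obtain points $(Q',s^\eta g)\in Y$ with $y(Q')=O(s^K)$. Therefore $\Psi(0,s^\eta g)=O(s^{K-C})$, where $C$ depends only on $\Psi$ and $\eta$. This is impossible for large $K$.
\end{proof}

Choose a complete rational fan in $\R^J$ which refines the hyperplanes $(e,-)=0$ and the fans of the varieties $L_e(0)$, for $0<|e|\le r$. Pull it back to $\R^m$. Each cone $\mathfrak d$ of codimension one which lies in one of these hyperplanes becomes a wall, with the function $f_\xi$ of any integral point $\xi$ in its relative interior. We call the resulting diagram $\mathfrak D_r$.

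\begin{lem}\label{outgoing}
Let $\mathfrak d\subset\ker\ell_d$ be a wall of $\mathfrak D_r$ with $|d|\ge2$ and $\tB d\in\mathfrak d$. Then its function is $1$ to order $r$.
\end{lem}

\begin{proof}
Otherwise take $k$ minimal such that some $h_{k,\zeta}$ is nonzero, and put $e=kd$. Let $\eta$ be an integral point in the relative interior of $\mathfrak d$. Then $\xi=K\tB e+\eta$ lies in the relative interior for all $K\ge0$. By translation invariance $\mu_{e'}(0,\xi)=0$ for $e'\ne0$. So \eqref{types} and the minimality of $k$ show that $\In_\xi L_e(0)$ is a nonzero sum of varieties $H_{k,\zeta}$.

Let $L^\circ\subset L_e(0)$ be the locus where the sum of all roots is zero. Translation gives $L_e(0)\cong L^\circ\times\C$, compatibly with $T$. Hence $L^\circ$ is irreducible of dimension $|e|-1$. The support of $\In_\xi L^\circ$ is a nonempty union of hypersurfaces $H_{k,\zeta}\cap F_e$ of $F_e$.

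Choose $j$ with $e_j>0$, let $T_j\cong\C^*$ act by scaling $R_j$, and let $Y$ be the closure of $T_jL^\circ$. It is irreducible of dimension $|e|$ and homogeneous of degree $\tB e$. It differs from $F_e$ because $|e|\ge2$. Consider the unit
$$\prod_i\prod_{Q_i(z)=0}R_i(z)^{\delta_i}$$
on $\cP_e$, with the roots counted with multiplicity. It equals $\pm1$ on $L_e(0)$, by the computation in Lemma~\ref{recip}. It is invariant under $s^{-\xi}$, and it has nonzero weight for $T_j$. So if points $s^{-\xi}\lambda P$, with $\lambda\in T_j$ and $P\in L^\circ$, converge in $\cP_e$, then $\lambda$ stays in a compact subset of $T_j$.

Consequently the support of $\In_\xi Y$ is the $T_j$-orbit of the support of $\In_\xi L^\circ$. This orbit is $F_e$, which contradicts Lemma~\ref{vanish}.
\end{proof}

\subsection{The expansion formula}
The following statement contains Theorem~\ref{A}.

\begin{thm}\label{expansion}
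If $\xi$ is $r$-generic, then $\theta_{p,\xi}=\vt_{p,\xi}$ to order $r$, for every $p\in\Z^m$.
\end{thm}

\begin{proof}
We work to order $r$. By Proposition~\ref{wall}, the series $\theta_{p,\xi}$ change by the wall-crossings of $\mathfrak D_r$. The automorphism attached to a closed path based at $\xi$ therefore fixes all $\theta_{p,\xi}$. Since $\theta_{p,\xi}=x^p(1+\cdots)$, induction on the order shows that it is the identity. Thus $\mathfrak D_r$ is consistent.

By Example~\ref{initial} and Lemma~\ref{outgoing}, $\mathfrak D_r$ is equivalent to a diagram made of the initial walls and of outgoing walls. By Theorem~\ref{unique} it is equivalent to $\mathfrak D$.

Finally, let $0<|e|\le r$, let $\eta$ be integral and $r$-generic, and let $\xi=K(p+\tB e)+\eta$ with $K\gg0$. The cycle $\In_\xi L_e(p)$ is a multiple of $F_e$, so it vanishes by Lemma~\ref{vanish}. Now Lemma~\ref{criterion} applies.
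\end{proof}

\begin{cor}
In any skew-symmetrizable cluster algebra, the $F$-polynomial of the cluster monomial with $g$-vector $p$ is $\sum_e\mu_e(p)y^e$.
\end{cor}

For an arc $\gamma$ in a triangulated surface, the $g$-vector is the index of $\gamma$ \cite{BZ}. The small solutions of \eqref{bethe} are then as numerous as the collections of substrings of dimension vector $e$ counted in \cite{BZ}. For closed curves they give the polynomials of the first kind.

\begin{example}
Consider the annulus, with $\tB=\left(\begin{smallmatrix}0&2\\-2&0\end{smallmatrix}\right)$. Let $p=(-k,k)$ and $e=(1,1)$. With $Q=(t-z_1,t-z_2)$ and constants $g_1,g_2$, the equations are
$$sg_1\frac{(z_1-z_2)^2}{z_1^k}=-1,\qquad sg_2\frac{z_2^k}{(z_1-z_2)^2}=-1.$$
For $k=1$ the unique solution is $z_1=s^2g_1g_2z_2$, $z_2=-sg_2(1-s^2g_1g_2)^{-2}$. It is small, and it accounts for the term $x_1/x_2$ of $\vt=\vt_{(-1,1)}=(1+x_1^2+x_2^2)/(x_1x_2)$.

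For $k=2$ we have two incompatible equations for $z_1/z_2$. So the constant term of $\vt_{(-2,2)}$ is zero. This agrees with $\vt^2-2$ and not with $\vt^2-1$.
\end{example}

\subsection{The product formula}
Let $\cL_e(p,q)\subset\cP_e\times\C$ be the closure of the family $L_e(p,q;a)$, $a\ne0$. Let $c_e(p,q)$ be the multiplicity of $F_e$ in its fibre over $a=0$.

\begin{thm}\label{product}
For all $p,q\in\Z^m$ we have $\vt_p\vt_q=\sum_ec_e(p,q)\,\vt_{p+q+\tB e}$.
\end{thm}

\begin{proof}
By Theorem~\ref{A} we must show, for each $e$, that
\begin{equation}\label{twoways}
\sum_{e'+e''=e}\mu_{e'}(p)\,\mu_{e''}(q)=\sum_{e'+e''=e}c_{e'}(p,q)\,\mu_{e''}(p+q+\tB e').
\end{equation}
Put $\xi=(1,\dots,1)$, and let $\mathcal X\subset\cP_e\times\C^2$ be the closure of the two-parameter family $s^{-\xi}L_e(p,q;a)$. By Lemma~\ref{recip}, at a point of $\mathcal X$ with $s=0$ all roots of $Q$ lie in $\{0,a\}$. Hence the projection $(R,a,s):\mathcal X\to\C^{|e|+2}$ is a finite branched covering near $(t^e,g,0,0)$, for general $g$. We compute its degree, which may be zero, over the two divisors $s=0$ and $a=0$.

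The components of $\{s=0\}$ are among the loci $Q=t^{e'}(t-a)^{e''}$. Each of these loci projects with degree one. By Lemma~\ref{factor} its multiplicity is $\mu_{e'}(p)\mu_{e''}(q)$. This gives the left side of \eqref{twoways}.

Now take a component of the fibre of $\cL_e(p,q)$ over $a=0$. At its general point write $Q=t^{e'}Q''$, where no $Q_i''$ vanishes at $0$. Apply Lemma~\ref{factor}, for all small $a$, to a small disc around $0$ and its exterior. It shows that the component lies in
$$Y_{e'}=\{(t^{e'}Q'',R)\in\cP_e\mid(Q'',\,R\bmod Q'')\in L_{e''}(p+q+\tB e')\}.$$
This variety is irreducible of dimension $|e|$, so the component equals it. The same lemma shows that the multiplicity of $Y_{e'}$ in the fibre is $c_{e'}(p,q)$.

Reduction modulo $Q''$ is a smooth $T$-equivariant map from the locus where $t^{e'}$ divides $Q$ to $\cP_{e''}$. It pulls back $L_{e''}(p+q+\tB e')$ to $Y_{e'}$, and $F_{e''}$ to $F_e$. So $F_e$ has multiplicity $\mu_{e''}(p+q+\tB e')$ in $\In_\xi Y_{e'}$. By Lemma~\ref{count}, the degree over $(g,0,s)$ is the right side of \eqref{twoways}.
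\end{proof}

\section{The Mirkovi\'c--Vilonen basis and theta functions}

We return to the seed of Section~\ref{unip}.

\subsection{The Mirkovi\'c--Vilonen basis}
Let $\cO=\C[[t]]$ and $\cK=\C((t))$. Let $\mathrm{Gr}=G^\vee(\cK)/G^\vee(\cO)$, and let $S$ be the $N^\vee(\cK)$-orbit of the base point. We identify $S$ with $N^\vee(\cO)\backslash N^\vee(\cK)$ by sending $u$ to $u^{-1}G^\vee(\cO)$.

A \emph{stable MV cycle of weight} $\nu$ is an irreducible component of the closure of $S\cap N_-^\vee(\cK)t^{-\nu}$. We use the same letter for such a cycle and for its intersection with $S$. The MV basis $\{b_Z\}$ of $\C[N]$ is indexed by these cycles \cite[Section 6]{BKK}. For dominant $\lambda$, pairing with the highest weight covector embeds $L(\lambda)$ in $\C[N]$. If $t^\lambda Z\subset\overline{\mathrm{Gr}^\lambda}$, this embedding sends the class of $t^\lambda Z$ under the geometric Satake correspondence to $b_Z$.

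Let $\mathcal S$ be the space of pairs $(a,u)$, where $a\in\C$ and $u$ is a rational map from $\mathbb P^1$ to $N^\vee$ with $u(\infty)=1$ and with no poles outside $\{0,a\}$. It is a locally closed part of the Beilinson--Drinfeld Grassmannian. Its fibre over $a=0$ is $S$. Expansion at $0$ and at $a$ identifies every other fibre with $S\times S$. Let $\cY(Z_1,Z_2)\subset\mathcal S$ be the closure of the family $Z_1\times Z_2$ over $a\ne0$. The orders of the poles are bounded on it, so it is a finite-dimensional variety.

\begin{thm}[{\cite[Theorem 7.11]{BKK}}]\label{fusion}
Let $Z_1,Z_2$ have weights $\nu_1,\nu_2$. Then $b_{Z_1}b_{Z_2}$ is a combination of the $b_Z$ of weight $\nu_1+\nu_2$. The coefficient of $b_Z$ is the multiplicity of $Z$ in the fibre of $\cY(Z_1,Z_2)$ over $a=0$.
\end{thm}

For $n\in\Z^m$ put
$$M_k=\Bigl\langle w_k\omega_{i_k}^\vee,\ \sum_{l\le k}n_l\beta_l\Bigr\rangle .$$
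The identity $s_i\omega_i^\vee+\omega_i^\vee+\sum_{j\ne i}a_{ij}\omega_j^\vee=0$ inverts this relation. With $M_0=0$, we have
\begin{equation}\label{lusztig}
n_k=-M_k-M_{k^-}-\sum_{l<k<l^+}a_{i_ki_l}M_l .
\end{equation}
The valuation of a vector over $\cK$ is the least valuation of its coordinates.

\begin{thm}[{\cite[Theorems 4.2 and 4.5]{Ka1}}]\label{kam}
Let $n\in\N^m$.
\begin{enumerate}
\item The classes of those $u\in N^\vee(\cK)$ with $\val(uv_k^\vee)=M_k$ for all $k$ form a dense open subset of a stable MV cycle of weight $\sum n_l\beta_l$. Each stable MV cycle arises from exactly one $n$, its \emph{Lusztig datum}.
\item If $\val X_k(u)=M_k$ for all $k$, then the class of $u$ belongs to this cycle.
\end{enumerate}
\end{thm}

In \cite{Ka1}, the hypothesis of (2) is stated in terms of factorization parameters. By the chamber ansatz these are the monomials in the $X_l$ whose exponents appear in \eqref{lusztig}.

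Write $M(Z)$ for the vector $M$ attached to $Z$. Its coordinates outside $J$ are a system of linear coordinates for the weight of $Z$. Define $p(Z)\in\Z^m$ by
$$p_k=n_k-n_{k^+},\qquad\text{where }n_{m+1}=0.$$
Both $M\mapsto n$ and $n\mapsto p$ are triangular and invertible over $\Z$. Hence
\begin{equation}\label{hat}
p(Z)=\hB\,M(Z)\qquad\text{for a matrix }\hB\in GL_m(\Z).
\end{equation}
Subtracting the instances of \eqref{lusztig} for $k$ and $k^+$ shows that the $(k,l)$ entry of $\hB$ is the number $b_{kl}$ of \eqref{matrix} whenever $k\in J$ or $l\in J$. So the columns of $\hB$ indexed by $J$ form $\tB$, and its rows indexed by $J$ give the relations \eqref{dualex}.

\begin{lem}\label{minors}
For each $k$ we have $x_k=b_Z$ for a cycle $Z$ with $p(Z)=\epsilon_k$.
\end{lem}

\begin{proof}
The flag minors belong to the MV basis \cite[Remark 2.10]{BKK}, so $x_k=b_Z$ for some $Z$. Put $\lambda=\omega_{i_k}$. Since $x_k$ spans the image of the weight space $L(\lambda)_{w_k\lambda}$, the cycle $t^\lambda Z$ is the closure of $N_-^\vee(\cO)t^{w_k\lambda}$. It contains the points $t^{w_l\lambda}$ for $l\le k$. The weight $w_l\lambda$ is the vertex indexed by $w_l$ of the moment polytope of $\overline{\mathrm{Gr}^\lambda}$, and hence also of that of $t^\lambda Z$.

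Therefore $\sum_{j\le l}n_j\beta_j=\lambda-w_l\lambda$ for $l\le k$, while the total weight is $\lambda-w_k\lambda$. So $n_l=1$ if $l\le k$ and $i_l=i_k$, and $n_l=0$ otherwise.
\end{proof}

\subsection{Comparison of multiplicities}
We compare $\cY(Z_1,Z_2)$ with $\cL_e(p,q)$ inside a space of loops. As that space has infinite dimension, we first express multiplicities topologically.

Let $\cY$ be a topological space with a continuous function $a:\cY\to\C$, and let $a(P)=0$. Consider the germs of paths $\gamma:[0,\varepsilon)\to\cY$ with $\gamma(0)=P$ and $a(\gamma(\tau))=\tau$. A \emph{sheet at $P$} is a class of such germs under homotopies through such germs. The number of sheets is unchanged if $\cY$ is replaced by a neighbourhood of $P$, or by its product with a Banach space.

\begin{lem}\label{sheets}
Let $\cY$ be an irreducible variety, $a$ a nonzero regular function, and $P$ a general point of a component $F$ of $\{a=0\}$. The multiplicity of $F$ is the number of sheets at $P$.
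\end{lem}

\begin{proof}
Near $P$, the variety $\cY$ is smooth away from $F$. So paths and homotopies as above lift uniquely to the normalization, where they start at one of the points over $P$. At such a point $a=y_1^k$ in local coordinates $y_1,y_2,\dots$. The sheets there correspond to the $k$ choices of a $k$-th root, since the other coordinates can be contracted. We conclude by Remark~\ref{normal}.
\end{proof}

\begin{prop}\label{compare}
The coefficient of $b_Z$ in $b_{Z_1}b_{Z_2}$ is $c_e(p(Z_1),p(Z_2))$ if
$$p(Z)=p(Z_1)+p(Z_2)+\tB e\qquad\text{with }e\in\N^J.$$
It is zero if $p(Z)$ is not of this form.
\end{prop}

\begin{proof}
Write $M=M(Z)$, $M'=M(Z_1)$, $M''=M(Z_2)$, and $p=\hB M'$, $q=\hB M''$. Put $e=M-M'-M''$. By \eqref{hat}, the condition in the statement means that $e\in\N^J$. If some coordinate of $e$ outside $J$ is nonzero, then $Z$ has the wrong weight and the coefficient vanishes. So we assume that $e\in\Z^J$. Put $\cY=\cY(Z_1,Z_2)$.

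We will use the following observation twice. If $u\in N^\vee(\cK)$ and $h\in N^\vee(\C)$ is general, then
\begin{equation}\label{generic}
\val X_k(hu)=\val(uv_k^\vee).
\end{equation}
Indeed, the translates of the highest weight covector under $N^\vee$ span the dual module.

\smallskip
\emph{Step 1: the space of loops.} By \eqref{generic}, a general point of $Z$ has a representative $u^0\in N^\vee(\C[t^{\pm1}])$ with $\val X_k(u^0)=M_k$ for all $k$. Choose $\rho>0$ such that no $X_k(u^0)$ vanishes on $0<|t|\le\rho$. Let $D$ be the disc $|t|<\rho$.

Let $\cW$ be the Banach algebra of series $\sum c_jt^j$ with $\sum|c_j|\rho^j<\infty$. It is the direct sum of the closed subalgebras $\cW_+$ and $\cW_-$ spanned by the powers $j\ge0$ and $j<0$. By Wiener's lemma, an element of $\cW$ is a unit if it has no zero on $\partial D$, and an element of $\cW_+$ is a unit of $\cW_+$ if it has no zero on $\overline D$.

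The exponential map identifies $N^\vee(\cW)$ and $N^\vee(\cW_\pm)$ with Banach spaces. Induction along the central series shows that multiplication
$$N^\vee(\cW_+)\times N^\vee(\cW_-)\to N^\vee(\cW),\qquad(u_+,u_-)\mapsto u_+u_-,$$
is a homeomorphism.

Let $\Omega\subset D\times N^\vee(\cW)$ be the open set of pairs $(a,u)$ such that each $X_k(u)$ is a unit of $\cW$ with winding number $M_k$. It contains $(0,u^0)$. Since the $X_k$ are coordinates on an open torus of $N^\vee$, the map $(a,u)\mapsto(a,X(u))$ is a homeomorphism from $\Omega$ onto the product of $D$ with the space of all such tuples of units.

\smallskip
\emph{Step 2: two closed subsets.} The first is
$$\cA=\{(a,u)\in\Omega\mid(a,u_-)\in\cY\}.$$
It is closed in $\Omega$, and it is homeomorphic over $D$ to an open subset of $\cY\times N^\vee(\cW_+)$.

Next consider the closed subset of $\Omega$ on which $t^{-M'_k}(t-a)^{-M''_k}X_k(u)$ lies in $\cW_+$ for all $k$. By the argument principle it is empty unless $e\geq0$. On this subset there are unique factorizations
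\begin{equation}\label{weier}
X_k(u)=t^{M'_k}(t-a)^{M''_k}\,Q_k(t)\,\varphi_k(t),
\end{equation}
where $Q_k$ is monic of degree $e_k$ with roots in $D$, and $\varphi_k\in\cW_+^\times$. They depend continuously on $(a,u)$. Divide with remainder:
$$\prod_l\varphi_l^{\hB_{kl}}=R_k+Q_k\psi_k,\qquad\deg R_k<e_k,\quad\psi_k\in\cW_+ .$$
Let $\cB$ be the closed subset on which moreover $(Q,R,a)\in\cL_e(p,q)$. Since $\hB\in GL_m(\Z)$, the data $(a,Q,R,\psi)$ determine $\varphi$, and hence $u$, continuously. The only further constraints on them are open: the point $a$ and the roots lie in $D$, and each $R_k+Q_k\psi_k$ is a unit. So $\cB$ is homeomorphic over $D$ to an open subset of $\cL_e(p,q)\times\cW_+^m$.

\smallskip
\emph{Step 3: $\cA\subset\cB$.} It suffices to treat a dense subset of $\cA$. So let $a\ne0$, and let the classes of $u$ at $0$ and $a$ lie in the open subsets of $Z_1$ and $Z_2$ given by Theorem~\ref{kam}(1). The loop $u$ extends holomorphically to $D\setminus\{0,a\}$.

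Replace $u$ by $hu$, with $h\in N^\vee(\C)$ general and close to $1$. This does not change $u_-$. By \eqref{generic}, the function $X_k(u)$ now has order $M'_k$ at $0$ and order $M''_k$ at $a$. The map $(h,t)\mapsto hu(t)$ is a submersion. By Sard's theorem we may therefore assume that $u$, restricted to $D\setminus\{0,a\}$, meets the reduced divisor $\prod X_k=0$ only at smooth points and transversally.

Then \eqref{weier} holds, and $\prod Q_k$ has simple roots different from $0$ and $a$. Let $z$ be a root of $Q_k$. The function $X_k'(u)$ is holomorphic at $z$, so \eqref{dualex} gives
\begin{equation}\label{binomial}
\prod_{l\neq k}X_l(u(z))^{b_{kl}}=-1.
\end{equation}
After substituting \eqref{weier}, this is exactly equation \eqref{graph} at $z$. Hence $(a,u)\in\cB$.

In particular, if $e$ has a negative coordinate then $\cA$ is empty. In that case $Z\not\subset\cY$, and the coefficient is zero. From now on $e\in\N^J$.

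\smallskip
\emph{Step 4: $\cB\subset\cA$.} Again it suffices to treat a dense subset. So let $a\ne0$, let $\prod Q_k$ have simple roots different from $0$ and $a$, and let \eqref{graph} hold. Every function on $N^\vee$ is a Laurent polynomial in the $X_k$. Hence $u$ extends meromorphically to $D$, with poles at most at $0$, $a$ and the roots.

At a root $z$ of $Q_k$, the function $X_k(u)$ has a simple zero, the other $X_l(u)$ do not vanish, and \eqref{binomial} holds. By \eqref{dualex} the function $X_k'(u)$ is holomorphic at $z$. By \eqref{upper} for $N^\vee$, so is $u$.

Thus $u_-=u_+^{-1}u$ is rational, with poles only at $0$ and $a$. At these points the $X_k(u)$ have orders $M_k'$ and $M_k''$. By Theorem~\ref{kam}(2), the two classes of $u_-$ lie in $Z_1$ and $Z_2$. Hence $(a,u)\in\cA$.

\smallskip
\emph{Step 5: a common general point.} We claim that
$$\{(0,u)\in\Omega\mid u_-\in Z\}=\{(0,u)\in\Omega\mid X_k(u)\in t^{M_k}\cW_+^\times\text{ for all }k\}.$$
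The inclusion $\supset$ is Theorem~\ref{kam}(2). Conversely, let $u_-\in Z$. Then $X_k(u)$ is holomorphic on $D\setminus\{0\}$, and its order at $0$ is at least $\val(uv_k^\vee)\ge M_k$. Its winding number is $M_k$. So its order is exactly $M_k$, and it has no other zero. This proves the claim.

Call this set $E$; it contains $(0,u^0)$. By the first description, $u\mapsto u_-$ is a continuous open map $E\to Z$. By the second, $u\mapsto(Q,R)$ is a continuous open map $E\to F_e$. Hence some point $P\in E$ has general image in both $Z$ and $F_e$.

If $P$ does not belong to $\cA=\cB$, then $Z\not\subset\cY$ and $F_e\not\subset\cL_e(p,q)$, so both multiplicities are zero. Otherwise we count the sheets of $\cA=\cB$ at $P$ by Lemma~\ref{sheets}. The description of $\cA$ in Step 2 gives the multiplicity of $Z$ in $\cY$, and the description of $\cB$ gives $c_e(p,q)$. Theorem~\ref{fusion} completes the proof.
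\end{proof}

\subsection{The two bases coincide}
We can now prove Theorem~\ref{B} in a precise form.

\begin{thm}\label{main}
Every stable MV cycle $Z$ satisfies
$$b_Z=\vt_{p(Z)}=\sum_e\mu_e(p(Z))\,x^{p(Z)+\tB e}.$$
No other theta function lies in $\C[N]$.
\end{thm}

\begin{proof}
We first show that for each $q\in\N^m$ there is a cycle $Z_q$ with $p(Z_q)=q$ and $b_{Z_q}=x^q$. This is clear for $q=0$, and for $q=\epsilon_k$ it is Lemma~\ref{minors}. Suppose that it holds for $q$ and $q'$. By Theorem~\ref{ghkk} we have $\vt_q\vt_{q'}=\vt_{q+q'}$. Comparing terms of lowest order in Theorem~\ref{product} gives $c_e(q,q')=0$ for $e\ne0$, while $c_0(q,q')=1$. Since $x^{q+q'}\ne0$ and the map $Z\mapsto p(Z)$ is injective, Proposition~\ref{compare} yields the claim for $q+q'$.

Now let $Z$ be arbitrary and put $p=p(Z)$. Write $b_Z=\sum_v\kappa_vx^v$ as a Laurent polynomial. If all coordinates of $q$ are large, then
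$$b_Zb_{Z_q}=\sum_v\kappa_v\,b_{Z_{q+v}}.$$
By Proposition~\ref{compare}, $\kappa_v=0$ unless $v=p+\tB e$ with $e\in\N^J$.

Fix such an $e$, and take $q$ so large that moreover $p+q+\tB e'\in\N^m$ for all $0\le e'\le e$. The same proposition gives $\kappa_{p+\tB e}=c_e(p,q)$. The theta functions $\vt_q$ and $\vt_{p+q+\tB e'}$ are monomials, so \eqref{twoways} reduces to $\mu_e(p)=c_e(p,q)$. Hence $b_Z=\vt_p$ by Theorem~\ref{A}.

Finally, the theta functions are linearly independent and the $b_Z$ span $\C[N]$. This gives the last assertion.
\end{proof}

\begin{cor}
Let $G$ be any complex simple group.
\begin{enumerate}
\item Every cluster monomial of $\C[N]$ belongs to the MV basis.
\item For every dominant weight $\lambda$, the subspace $L(\lambda)\subset\C[N]$ is spanned by theta functions. They are the fundamental classes of the MV cycles in $\overline{\mathrm{Gr}^\lambda}$.
\end{enumerate}
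\end{cor}

\begin{proof}
Cluster monomials are theta functions by Theorem~\ref{ghkk}, and they lie in $\C[N]$. So (1) follows from Theorem~\ref{main}. Part (2) follows from the same theorem and the definition of the $b_Z$.
\end{proof}

\end{document}
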